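\documentclass[11pt,twoside,leqno]{amsart}
\usepackage{amssymb,amsmath,times}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title[Residues along entire curves]{Residues along entire curves\\
and Lang's hyperbolicity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lang conjectured that a projective variety $X$ all of whose subvarieties are of general type contains no entire curve. Guo, Hou and Xie recently settled the case of surfaces. We show that, in any dimension, if such an $X$ contains a differentially algebraic entire curve, for instance a leaf of an arbitrarily singular foliation by curves, then it contains a Brody curve of {\em order at most one}.

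We also prove the conjecture when $X$ maps to an abelian variety with fibers of dimension $\le 2$. It therefore holds for every smooth threefold whose fundamental group has an infinite linear representation.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}\scriptsize
\centerline{\bf Table of contents}\smallskip
{\bf 1.~Introduction\dotfill\pageref{S1}.}

{\bf 2.~Differential equations of an entire curve\dotfill\pageref{S2}.}

{\bf 3.~Residues of flat forms\dotfill\pageref{S3}.}

{\bf 4.~Discs of superlinear area\dotfill\pageref{S4}.}

{\bf 5.~Three successive limits\dotfill\pageref{S5}.}

{\bf 6.~Fibrations over abelian varieties\dotfill\pageref{S6}.}

{\bf 7.~Appendix: formal leaves\dotfill\pageref{S7}.}
\end{minipage}
\end{center}

\section*{\S1.~Introduction}\label{S1}

According to a conjecture of Lang \cite{Lang}, a complex projective variety $X$ whose positive-dimensional subvarieties, $X$ included, are all of general type should contain no {\sl entire curve}, {\em i.e.} no nonconstant holomorphic image of $\C$. A very general hypersurface $X\subset\P^{n+1}$ of degree $d\ge 2n+1$, $n\ge2$, satisfies this hypothesis (\cite{Ein,Xu,Voisin}). The Kobayashi conjecture in these degrees is thus a special case. Two approaches have been developed.

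The first one seeks so many algebraic differential equations that no entire curve can satisfy them all. Siu \cite{Siu} proposed to differentiate a jet differential along slanted vector fields, Merker \cite{Merker} built such fields with effective pole order, and algebraic degeneracy in generic hypersurfaces of high degree followed (\cite{DMR}). Hyperbolicity was proved in \cite{Siu,Brotbek}, then in degree $O(n^4)$ in \cite{BK}. By another method, \cite{GHX1} reaches the optimal degree for almost every hypersurface of large dimension.

The second one studies the foliation that remains when no further equation is available. McQuillan \cite{McQ} showed that a foliated surface of general type has no Zariski dense parabolic leaf. Guo, Hou and Xie \cite{GHX2} recently removed the foliation from this hypothesis. They lift the curve to a foliated jet variety and reduce its singularities. They show that typical leaves have linear area growth, and they conclude by using that, $X$ being a surface, holonomy expands {\em every} transverse direction.

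In higher dimension, bigness of $K_X$ controls only a determinant. We show here that this is enough to bring the order of growth down to one (Theorem~1), with no reduction of singularities. When a holomorphic $1$-form forces quadratic growth, the same residue calculus gives a contradiction, and Lang's conjecture follows for irregular threefolds (Theorem~2).

These results fall short of the full conjectures of Lang and of Kobayashi. Theorem~1 does not exclude curves of order $\le1$, and it concerns differentially algebraic curves only.

Several ideas are borrowed. Computing the conormal degree by residues of Bott's connection goes back, in this subject, to \cite{McQ,Brunella}. The choice of a curve with minimal jet closure, the role of Cauchy transforms and the threshold of linear growth all appear, for surfaces, in \cite{GHX2}. Lemma~5 is inspired by the theorem of Jones and Wolff \cite{JW} that harmonic measure has dimension $\le1$. Lemma~1 uses an auxiliary polynomial as in algebraicity criteria for leaves (\cite{Bost}).

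\section*{\S2.~Differential equations of an entire curve}\label{S2}

\subsection*{Lifts and growth}
For a holomorphic map $f$ from a plane domain to $\P^N$, let $\mu_f:=f^*\omega_{FS}$ and let $|df|^2$ be the density of $\mu_f$. Discs are denoted by $D(a,r)$, and $D_r:=D(0,r)$. A {\sl Brody curve} is an entire curve with $|df|$ bounded. We use Brody's lemma \cite{Brody} in the following form. If $f$ is defined on $D(a,2\rho)$, there is a subdisc $D(z,R\ell)$ on which $\ell|df|\le2$, with:
\[
\ell\,|df(z)|=1,\qquad
4R\ge\rho\sup_{D(a,\rho)}|df|\ge\sqrt{\mu_f(D(a,\rho))/\pi}.
\]

For $f$ nonconstant, let $Y_j(f)$ be the Zariski closure of its lift to the $j$-th stage of the Demailly-Semple tower of $\P^N$ (\cite{Dem97}). Thus $Y_0(f)$ is the closure of its image. We call $f$ {\sl differentially algebraic} if the $\dim Y_j(f)$ are bounded. This holds if each affine coordinate of $f$ satisfies an algebraic differential equation. It also holds if $f$ is the image, under a morphism, of a curve tangent to an algebraic foliation of rank one and not contained in its singular set.

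\begin{theorem}
Let $f:\C\to\P^N$ be a differentially algebraic entire curve. There is a Brody curve $g$, with $Y_j(g)\subset Y_j(f)$ for all $j\ge0$, which has one of the following two properties.
\begin{itemize}
\item The Zariski closure of $g(\C)$ is not of general type.
\item For every $\delta>0$, there is $C_\delta$ such that:
\begin{equation}\label{one}
\mu_g\big(D(a,r)\big)\le C_\delta\,r^{1+\delta}\qquad(a\in\C,\ r\ge1).
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}
Let $X$ be a projective variety whose positive-dimensional subvarieties are all of general type. If $X$ admits a morphism to an abelian variety with all fibers of dimension $\le2$, then $X$ is Kobayashi hyperbolic.
\end{theorem}

The case of finite fibers is contained in \cite{NWY}. Theorem~2 and its corollary, unlike Theorem~1, rely on \cite[Theorem~1.1]{GHX2}: {\em no entire curve is Zariski dense in a projective surface of general type}.

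\subsection*{Comments about applications}
If a very general hypersurface of degree $\ge2n+1$ in $\P^{n+1}$ contains a differentially algebraic entire curve, then by Theorem~1 it contains a Brody curve satisfying \eqref{one}. From Theorem~2 we deduce:

\begin{corollary}
Let $X$ be a smooth projective threefold whose positive-dimensional subvarieties are all of general type. If $\pi_1(X)$ has a complex linear representation with infinite image, for instance if $b_1(X)>0$, then $X$ is hyperbolic.
\end{corollary}

\proof
An entire curve would be Zariski dense, by \cite{GHX2}. By Yamanoi \cite{Yam}, the existence of such a curve forces all linear representations of $\pi_1(X)$ to have virtually abelian image. So a finite \'etale cover of $X$ has a nonconstant Albanese map, and Theorem~2 applies to this cover.
\endproof

\subsection*{A minimal system}
In Theorem~1, replace $f$ by an entire curve $g$ with all $Y_j(g)\subset Y_j(f)$ and with $\max_j\dim Y_j(g)$ as small as possible. Call {\sl solution} a nonconstant map $g$, on any plane domain, with all $Y_j(g)\subset Y_j(f)$, and call it {\sl generic} if all these inclusions are equalities. Reparametrizations and nonconstant limits of solutions are solutions. By minimality, {\em every entire solution is generic}. Brody's lemma provides a Brody solution, so we may assume that $Z:=Y_0(f)$ is of general type.

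Fix a countable algebraically closed field $\Bbbk\subset\C$ over which the $Y_j(f)$ are defined, and coordinates such that $x:=Z_1/Z_0$ is nonconstant on $Z$. The field $\Bbbk(Y_j(f))$ is generated by the derivatives of order $\le j$ of the $Z_i/Z_0$ with respect to $x$. For large $j$, it is a fixed field $K$, stable under $\partial:=d/dx$. A {\sl model} means a smooth projective model over $\Bbbk$. A generic solution $g$ embeds $K$ in the meromorphic functions, so each point $z$ of its domain defines a valuation $v_z(a):=\ord_z a(g)$ of $K$.

By a {\sl jet differential} of weight $m$ and degree $e$, we mean a section $P$ of some $E_{j,m}T^*_{\P^N}\otimes\mathcal O(e)$, defined over $\Bbbk$, with $P(f)\not\equiv0$. Then $P(g)\not\equiv0$ for every generic solution $g$. Examples are $Z_0$ and $W:=Z_0Z_1'-Z_1Z_0'$. Clearing denominators with powers of these two, one writes any finite subset of $K^*$ as quotients $P_i/Q$ of jet differentials of equal weight and degree.

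\subsection*{Organization}
Sections~3, 4 and~5 prove Theorem~1. Section~6 proves Theorem~2. The appendix establishes a lemma used in both.

\section*{\S3.~Residues of flat forms}\label{S3}

\subsection*{Flat forms}
A form $\tau\in\Omega_{K/\Bbbk}$ is {\sl contact} if $\tau(\partial)=0$. On contact forms, the Lie derivative $\nabla:=L_\partial=i_\partial d$ is Bott's connection. A {\sl flat form} is a generator $\omega$ of $\det E$, where $E$ is a $\nabla$-stable space of contact forms. We write:
\[
\nabla\omega=c_\omega\,\omega,\qquad\eta_\omega:=c_\omega\,dx.
\]
Modulo contact forms, $\eta_{a\omega}=\eta_\omega+da/a$. For a model $Y$, a valuation $v$ and a nonzero rational tensor $\omega$, let $v_Y(\omega)$ be the least valuation of the coefficients of $\omega$ in a local frame on $Y$ at the center of $v$. Given $Y$ and $\omega$, this depends only on finitely many values $v(a)$.

A {\sl formal leaf} of $\partial$ is a $\Bbbk$-embedding $K\to\kappa((t))$, for some field $\kappa$, which induces a nontrivial valuation and for which $d/dt$ is proportional to $\partial$ on $K$.

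\begin{lemma}
The valuations of the formal leaves of $\partial$ form a countable set. If such a valuation $v$ is not divisorial, there are $y_1,\dots,y_h\in K$ such that, for every $M$, some $p\in K^*$ is a polynomial of degree $\le m$ in the $y_i$ with $v(p)\ge Mm>0$.
\end{lemma}

The proof is in the appendix. Now let $v$ be a {\em divisorial} valuation of a formal leaf, with uniformizer $\pi$. Take a multiple $\partial_0$ of $\partial$ which preserves $\mathcal O_v$ and sends some element of $\mathcal O_v$ to a unit. Then $d/dt=\phi\,\partial_0$ with $\phi\in\kappa[[t]]$. Since $d\pi/dt$ has order $v(\pi)-1$, the element $\partial_0\pi$ is a unit. So $\partial_\pi:=(\partial\pi)^{-1}\partial$ preserves $\mathcal O_v$.

Write a flat form as $\omega=\pi^n\omega_0$, with $\omega_0$ primitive in $\Lambda^\bullet\Omega_{\mathcal O_v/\Bbbk}$, and put $v(\omega):=n\,v(\pi)$. As $L_{\partial_\pi}$ preserves regular forms, we get:
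\begin{equation}\label{res}
\eta_\omega\equiv n\,\frac{d\pi}{\pi}+c_0\,d\pi\quad\text{with }c_0\in\mathcal O_v,
\qquad\text{and}\qquad v(\omega)\ge v_Y(\omega)\ \text{ for all }Y.
\end{equation}

\subsection*{A uniform bound}
The next lemma takes the place of the reduction of singularities. We set $u^-:=\max(0,-u)$.

\begin{lemma}
For each flat form $\omega$, there is $C$ such that all divisorial valuations $v$ of formal leaves satisfy $|v(\omega)|\le C\big(v(c_\omega)^-+v(x)^-\big)$.
\end{lemma}

\proof
If $c_\omega,x\in\mathcal O_v$, then $v(\omega)=0$ by \eqref{res}. So it suffices to fix $a\in K^*$ and to show that $\varrho:=v(\omega)/v(a)$ takes finitely many values on those $v$ with $w:=v(a)\ne0$. We normalize $v(\pi)=1$.

Put $\theta:=(a/\partial a)\,\partial$ and $h:=\eta_\omega(\theta)$. Let $F(h,\theta h,\dots,\theta^ph)=0$ be an irreducible relation over $\Bbbk$ with $p$ minimal. Let $F_0,\dots,F_p\in K$ be the values of the partial derivatives of $F$. All this is independent of $v$.

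Taylor expansion along $\partial_\pi$ embeds $K$ in $\kappa((t))$, where $\kappa$ is the residue field of $v$. Change $t$ so that $a\in\kappa^*t^w$. Then $\theta=w^{-1}t\,d/dt$ and $h=\varrho+O(t)$. Hence $F(\varrho,0,\dots,0)=0$, and we may assume that $F$ vanishes on the whole first coordinate axis.

The derivations of $\kappa/\Bbbk$, acting on coefficients, and $t\,d/dt$ commute with $\theta$. Since $v$ is divisorial, they span $\operatorname{Der}_\Bbbk(K,\kappa((t)))$. For each such $\delta$, the series $\xi=\delta h$ lies in $t\kappa[[t]]$ and satisfies:
\[
F_0\,\xi+F_1\,\theta\xi+\dots+F_p\,\theta^p\xi=0.
\]
As $dh,\dots,d\theta^{p-1}h$ are independent, we obtain $p$ solutions independent over $\kappa$, hence $p$ solutions of distinct orders $e_1,\dots,e_p>0$. Let $[\bar F_0:\dots:\bar F_p]$ be the value of $[F_0:\dots:F_p]$ at $t=0$. The polynomial $\sum\bar F_i\lambda^i$ has the $p$ nonzero roots $e_j/w$, so $\bar F_0\ne0$.

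Thus some limit, at $(\varrho,0,\dots,0)$, of tangent hyperplanes to $\{F=0\}$ does not contain the axis. This means that Whitney's condition (a) fails there, which happens at only finitely many points of the axis (\cite{Whitney}).
\endproof

\subsection*{Tame points}
For each flat $\omega$, fix a jet differential $S_\omega$ which is a multiple of $Z_0^2$ times a high power of a common denominator of $c_\omega$ and $x$. For a generic solution $g$, the order $\ord_zS_\omega(g)$ then dominates the right-hand side in Lemma~2 evaluated at $v_z$. Moreover:
\[
b_\omega(g):=g^*\eta_\omega/dz=P(g)/S_\omega(g),
\]
where $P$ is zero, or has the degree of $S_\omega$ and one more unit of weight.

We call $z$ {\sl tame} for $(\omega,Y)$ if $b_\omega(g)$ has at most a simple pole at $z$, with an integer residue $n$ such that:
\begin{equation}\label{tame}
n\ge(v_z)_Y(\omega),\qquad|n|\le\ord_zS_\omega(g).
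\end{equation}
This is invariant under local biholomorphisms of the source. The definitions, \eqref{res} and Lemma~2 give:

\begin{lemma}
Let $v$ be the trivial valuation, or a divisorial valuation of a formal leaf. There is a finite subset of $K^*$ such that $z$ is tame for $(\omega,Y)$ whenever $v_z$ agrees with $v$ on this subset.\qed
\end{lemma}

\section*{\S4.~Discs of superlinear area}\label{S4}

\subsection*{Thick sequences}
Consider generic solutions $f_i$ on $D_{50r_i}$, with $r_i\to\infty$ and with uniformly bounded derivatives, and put $A_i:=\mu_{f_i}(D_{r_i})$. We call the sequence {\sl thick} if, for some $s\in(1,2)$ and some $C$:
\begin{equation}\label{thick}
A_i\ge r_i^s,\qquad\mu_{f_i}\big(D(a,\rho)\big)\le CA_i\,(\rho/r_i)^s\ \text{ for all subdiscs.}
\end{equation}
Let $\nu_i$ be the image of $\mu_{f_i}/A_i$ under $z\mapsto z/r_i$. We pass to subsequences freely, so $\nu_i\to\nu$. The measure $\nu$ has no atom and $\nu(\overline D_1)\ge1$.

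{\em A Brody solution $g$ violating \eqref{one} has a thick sequence of translates.} Indeed, let $M(r):=\sup_a\mu_g(D(a,r))$. Then $M(r)\le Cr^2$, and by covering, $M(\rho)\le C(\rho/r)^2M(r)$ for $\rho\ge r$. For some $s\in(1,2)$, the ratio $M(r)/r^s$ is unbounded. Take radii $r_i\to\infty$ at which it is at least as large as at all smaller radii, and centers at which the area is $\ge M(r_i)/2$.

\begin{lemma}
Let $P$ be a jet differential of weight $m$. There is $c>0$ with the following property. If a solution $g$ on $D(a,2\rho)$ has area $\ge1/c$ on $D(a,\rho)$, there is a subdisc $D(z,\ell)$ on which:
\[
c\le\ell\,|dg|\le1,\qquad\ell^m\|P(g)\|\ge c.
\]
\end{lemma}

\proof
Otherwise, Brody's lemma rescales a sequence of counterexamples to an entire solution $g_\infty$. This solution is generic, so $dg_\infty$ and $P(g_\infty)$ have no zero on some small closed disc. This is a contradiction.
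\endproof

We call $z$ an {\sl anchor} for $P$. In a thick sequence, $\ell$ is bounded below and $\|P(f_i)\|$ is bounded above on $D_{49r_i}$. Apply Jensen's formula at an anchor $z\in D_{6r_i}$, for $t\le20r_i$. Both the number of zeros of $P(f_i)$ in $D(z,t)$ and the mean of $\big|\log\|P(f_i)\|\big|$ on this disc are then at most:
\begin{equation}\label{jensen}
CA_i\,(t/r_i)^s+C\log(2+\ell).
\end{equation}
For the translates constructed above, this remains true for all $t\ge r_i$ with the exponent $2$ instead of $s$. Note also that $|b_\omega(f_i)|\le C/\ell\le C'$ at an anchor for $S_\omega$.

\subsection*{Absence of defects}

\begin{lemma}
For each thick sequence, there is $\gamma\in(0,1)$ such that every jet differential $P$ satisfies:
\[
\frac1{r_i^2}\int_{D_{3r_i}}\big|\log\|P(f_i)\|\big|=O(A_i^{1-\gamma}).
\]
Hence, if $P$ has degree $e$, the zero divisor of $P(f_i)$, rescaled and divided by $A_i$, tends to $e\nu$ on $D_3$.
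\end{lemma}

\proof
Put $u(w):=A_i^{-1}\big(\log\|P(f_i)\|(r_iw)-C\big)\le0$, so that $\Delta u\ge-2\pi e\nu_i$. Let $\varepsilon:=A_i^{-1/10}$ and cover $D_5$ by a grid of closed squares of side $\varepsilon$. Let $\Sigma$ be the union of those of $\nu_i$-mass $\ge\varepsilon^5$, and let $d$ be the distance to $\Sigma$. Each of these squares is within $2\varepsilon$ of a rescaled anchor.

The remaining part $\nu'$ of $\nu_i$ on the grid has mass $O(\varepsilon^3)$. By \eqref{thick}, its potential $p(w):=\int\log\frac{100}{|w-\zeta|}\,d\nu'(\zeta)$ is $O(\varepsilon^2)$. So $u':=u-ep\le0$ is subharmonic on $D_5\setminus\Sigma$, and \eqref{jensen} gives:
\begin{equation}\label{mean}
\frac1{\rho^2}\int_{D(w,\rho)}|u'|\le C\rho^s
\qquad\big(|w|\le4,\ \ \varepsilon\le\rho\le1,\ \ d(w)\le10\rho\big).
\end{equation}

Fix $q$ with $|q|\le3.1$ and $d(q)\ge10\varepsilon$. Let $m$ be the mean of $|u'|$ on the circle $|w-q|=2\varepsilon$, and let $G\ge0$ be the Green function of $D_5\setminus\Sigma$ with pole $q$. By Harnack's inequality, the Poisson modification of $u'$ in $D(q,2\varepsilon)$ is $\le-m/3$ on $D(q,\varepsilon)$. So by the maximum principle:
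\[
m'G\le|u'|\ \text{ outside }D(q,2\varepsilon),\qquad m':=\frac{m}{3\log(10/\varepsilon)}.
\]
The function $F:=m'(w-q)\,\partial G/\partial w$ is holomorphic on $\{w\in D_4:d(w)>\varepsilon\}$, and $|F(q)|=m'/2$. By \eqref{mean} and the gradient estimate for harmonic functions, $|F|\le C\varepsilon^{s-1}$ where $d=\varepsilon$, and $|F|\le C$ on the rest of the boundary.

Seen from $q$, the part $\{d=\varepsilon\}$ of the boundary has harmonic measure $\ge c>0$, with $c$ independent of $i$, $q$ and $P$. Indeed, the Green potential of $\nu_i|_{\Sigma\cap D_2}$ in $D_4$ is bounded above by \eqref{thick}, and it is bounded below at $q$ because this measure has mass $\ge1/2$. The two-constants theorem now yields:
\[
m\le C\,\varepsilon^{c(s-1)}\log(1/\varepsilon).
\]
Integrate in $q$, and use \eqref{mean} near $\Sigma$. The last assertion follows from the Poincar\'e-Lelong formula.
\endproof

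\subsection*{Almost all points are tame}

\begin{lemma}
In a thick sequence, the number of points of $D_{2r_i}$ which are not tame for a given pair $(\omega,Y)$ is $o(A_i)$.
\end{lemma}

\proof
Let $\lambda_i:=A_i^{-1}\sum\delta_{v_z}$, summed over these points. This is a measure on the compact metrizable space $(\Z\cup\{\pm\infty\})^{K^*}$. By Lemma~3, each $v_z$ is nonzero somewhere on a fixed finite set, so the masses are bounded by Lemma~5. Suppose that a limit $\lambda$ is nonzero.

Each $|v(a)|$ is $\lambda$-integrable, by Lemma~5. So $\lambda$-almost every $v$ is a nontrivial $\Z$-valued valuation, and a pointwise limit of valuations $v_z$ of non-tame points. Take the ultraproduct, coefficient by coefficient, of the Laurent expansions at these points. This gives a formal leaf with valuation $v$.

By Lemma~1, one such $v$ is an atom of $\lambda$. By Lemma~3, it is not divisorial. Let $y_1,\dots,y_h$ and $p$ be as in Lemma~1, and let $Q$, of degree $e$, be a common denominator of the $y_j$. Lemma~5 applied to $Q^mp$ gives:
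\[
Mm\,\lambda(\{v\})\le me\,\nu(\overline D_2),
\]
which is absurd for large $M$.
\endproof

\subsection*{A flat form of positive degree}
Fix a continuous $\chi\ge0$ with compact support in $D_2$ and equal to $1$ on $\overline D_1$. Along a subsequence, the limits:
\[
\langle\omega\rangle_Y:=\lim\frac1{A_i}\sum_z\chi(z/r_i)\,(v_z)_Y(\omega)
\]
exist for all nonzero rational tensors $\omega$ and all models $Y$. By Lemma~5, they vanish on $K^*$. So a subspace $E\subset\Omega_{K/\Bbbk}$ has a degree $\deg_YE:=\langle\omega\rangle_Y$, where $\omega$ generates $\det E$. For fixed $Y$, these degrees are bounded above, since each $\Omega_Y^p$ is a subbundle of a sum of line bundles.

\begin{lemma}
There are a flat form $\omega$ and a model $Y'$ with $\langle\omega\rangle_{Y'}>0$.
\end{lemma}

\proof
The lift of $f_i$ to a model $Y$ has the holomorphic derivative $x'\partial$, where $x'=W/Z_0^2$. Since $W$ and $Z_0^2$ have the same degree, Lemma~5 gives $\langle\partial\rangle_Y\ge0$. This is McQuillan's tautological inequality.

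Let $Y$ dominate a model $Z'$ of $Z$, and let $\omega_Z$ be a rational top form on $Z'$. A multiple of $K_{Z'}$ is equivalent to $\{Z_0=0\}$ plus an effective divisor, so $\langle\omega_Z\rangle_Y>0$. Hence $\langle i_\partial\omega_Z\rangle_Y>0$. The supremum $\sigma$ of $\deg_Y$ on spaces of contact forms is therefore positive. Let $q:=\dim Y$ and choose such a space $E$ with $\deg_YE>\sigma-\sigma/(q+1)$.

Put $E_j:=E+\nabla E+\dots+\nabla^jE$ and $E_{-1}:=0$. Then $E_q$ is $\nabla$-stable, and $\nabla^j$ induces a $K$-linear surjection $E\to E_j/E_{j-1}$, with kernel $F_j$. Choose models $Y\leftarrow Y^0\leftarrow\dots\leftarrow Y^q$ as follows. On $Y^0$, the spaces $E$ and $F_j$ extend to subbundles of the pullback of $\Omega_Y$. On $Y^{j+1}$, the ideal of the coefficients of $\partial$ on $Y^j$ is locally generated by one rational function $\phi_j$.

For a local section $\tau_0$ of the bundle $E$, the contact forms $\tau_{j+1}:=\phi_j^{-1}i_\partial d\tau_j$ are regular on $Y^{j+1}$, and:
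\[
\nabla^j\tau_0\equiv\phi_0\cdots\phi_{j-1}\,\tau_j\pmod{E_{j-1}}.
\]
Take the wedge product of the $\tau_j$, where $0\le j\le q$ and where $\tau_0$ runs through a local frame of $E/F_j$. It is regular on $Y^q$ and it generates $\det E_q$. Since all $\langle\partial\rangle_{Y^j}\ge0$, we get:
\[
\deg_{Y^q}E_q\ge\deg_YE+\sum_{j=1}^q\big(\deg_YE-\deg_YF_j\big)>0.
\]
\endproof

\section*{\S5.~Three successive limits}\label{S5}

We now prove Theorem~1. Suppose that no Brody solution has property \eqref{one} for all $\delta$. Then each of them has a thick sequence of translates. We use this three times.

\subsection*{Removing the non-tame points}
Call an entire solution $g$ {\sl tame} if it is a locally uniform limit of generic solutions, on discs exhausting $\C$, whose points are eventually all tame for any given pair $(\omega,Y)$. There are countably many pairs, so this property survives affine reparametrizations and nonconstant limits. By Cauchy's formula, each $b_\omega(g)$ then has only simple poles, with:
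\begin{equation}\label{bound}
|\Res_zb_\omega(g)|\le\ord_zS_\omega(g).
\end{equation}

Take any thick sequence. Let $B_i$ be the set of points of $D_{2r_i}$ which are not tame for one of the first $n_i$ pairs. If $n_i\to\infty$ slowly, then $\#B_i=o(A_i)$ by Lemma~6. The domain $\C\setminus(B_i\cup\{2r_i,3r_i\})$ has hyperbolic area $2\pi(\#B_i+1)=o(A_i)$. So it has a universal covering $\varphi_i$ by $D_1$ with:
\[
\varphi_i(0)\in D_{r_i},\qquad|d(f_i\circ\varphi_i)(0)|\to\infty.
\]
By the Schwarz lemma for $\C\setminus\{2,3\}$, a fixed disc $D_c$ is sent into $D_{2r_i}$. Brody's lemma, applied to $f_i\circ\varphi_i$ on $D_c$, gives a {\em tame} Brody solution $g_1$.

\subsection*{Removing the entire part}
We next find a tame Brody solution $g_2$ and an integer $n\ge2$ such that every $b=b_\omega(g_2)$ satisfies:
\begin{equation}\label{ML}
b^{(n)}(z)=(-1)^n\,n!\sum_\zeta\frac{\Res_\zeta b}{(z-\zeta)^{n+1}}.
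\end{equation}
Let $(f_i)$ be a thick sequence of translates of $g_1$. For each $\omega$, put:
\[
H:=b_\omega(f_i)-\sum_{|\zeta|<3r_i}\frac{\Res_\zeta b_\omega(f_i)}{z-\zeta}.
\]
This function is holomorphic on $D_{3r_i}$. The absolute values of these residues add up to $O(A_i)$, by \eqref{jensen} and \eqref{bound}. So $|H|=O(A_i)$ at every anchor for $S_\omega$. Also, $\log^+|H|$ is subharmonic and has mean $O(A_i^{1-\gamma})$ on $D_{3r_i}$, by Lemma~5.

Fix an anchor $z_0\in D_{2r_i}$ and mark the points of $D_{2r_i}$ where $H=H(z_0)\pm1$. By Jensen's formula, there are $O(A_i^{1-\gamma})$ marks. Do this for the first $n_i$ flat forms, with $n_i\to\infty$ so slowly that there are at most $A_i^{1-\gamma/2}$ marks in all.

Cover $D_{r_i}$ by the unit discs centered at the marks and by $O(A_i^{1-\gamma/2}\log r_i)$ discs $D(a,\rho)$ such that $D(a,4\rho)\subset D_{2r_i}$ contains no mark. The unit discs carry area $o(A_i)$, so one of the other discs carries area $\ge A_i^{\gamma/3}$. Its double contains anchors. By Schottky's theorem, $|H|\le A_i^{C_1}$ on $D(a,2\rho)$ for each $\omega$ and for $i$ large, with an absolute constant $C_1$.

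Brody's lemma in $D(a,2\rho)$ gives rescaled maps $h_i$ on $D_{R_i}$, with $|dh_i|\le2$ and $R_i\ge cA_i^{\gamma/6}$. They converge to a tame Brody solution $g_2$. On $D_{R_i/4}$, the function $b_\omega(h_i)$ differs from the sum of its pol terms in $D_{R_i/2}$ by a holomorphic function bounded by $R_i^{C_2}$. For $n>C_2$, the $n$-th derivative of this difference tends to $0$. By Jensen's formula and \eqref{bound}, the absolute values of the residues in $D_t$ add up to $O(1+t^2)$, uniformly for $t\le R_i/2$. So for $n\ge2$ we may pass to the limit in the sum, and \eqref{ML} follows.

\subsection*{Vanishing of the mean residue}
Let now $(f_i)$ be a thick sequence of translates of $g_2$, and fix $\omega$. We claim that:
\begin{equation}\label{zero}
\sum_z\chi(z/r_i)\,\Res_zb_\omega(f_i)=o(A_i).
\end{equation}
Put $\beta_i(w):=(r_i/A_i)\,b_\omega(f_i)(r_iw)$. Let $\sigma_i$ be the atomic measure formed by its residues in $D_{5/2}$, and write:
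\[
\beta_i=\mathcal C_i+H_i,\qquad\mathcal C_i(w):=\int\frac{d\sigma_i(\zeta)}{w-\zeta}.
\]
Consider any subsequence along which $\sigma_i\to\sigma$. By Lemma~5 and \eqref{bound}, $|\sigma|\le C\nu$. As $s>1$, the Cauchy transform $\mathcal C$ of $\sigma$ is continuous.

Each $p\in D_2\cap\operatorname{supp}\nu$ is a limit of rescaled anchors $w_i$ for $S_\omega$. There, $\beta_i(w_i)=O(r_i/A_i)\to0$. An anchor disc $D(z,\ell)$ contains no pole, so \eqref{jensen} and \eqref{bound} give:
\[
\int_{D(w_i,\varepsilon)}\frac{d|\sigma_i|(\zeta)}{|w_i-\zeta|}
\le C\varepsilon^{s-1}+C\,\frac{r_i}{A_i}\,\frac{\log(2+\ell)}{\ell}.
\]
Hence $\mathcal C_i(w_i)\to\mathcal C(p)$ and $H_i(w_i)\to-\mathcal C(p)$.

By \eqref{ML} and the quadratic form of \eqref{jensen}, the $H_i^{(n)}$ are uniformly bounded on $D_2$. Using $n$ distinct points $p$, we see that the $H_i$ are bounded as well. Let $H$ be a limit. The continuous function $\mathcal C+H$ vanishes on $D_2\cap\operatorname{supp}\nu$ and is holomorphic elsewhere in $D_2$. By Rad\'o's theorem, it is holomorphic on $D_2$. So $\sigma=0$ on $D_2$, which proves \eqref{zero}.

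\subsection*{Conclusion}
Since $g_2$ is tame, each $f_i$ can be approximated by a generic solution $\widetilde f_i$ all of whose points are tame for the first $i$ pairs. We take $\widetilde f_i$ so close that the new sequence is thick and that, for the first $i$ flat forms, the sum in \eqref{zero} changes by at most $1$. Lemma~7, applied to $(\widetilde f_i)$, provides a pair with $\langle\omega\rangle_{Y'}>0$. By \eqref{tame}, the sum in \eqref{zero} is then $\ge cA_i$ along a subsequence. This contradiction proves Theorem~1.\qed

\section*{\S6.~Fibrations over abelian varieties}\label{S6}

We prove Theorem~2. The curves are no longer known to be differentially algebraic, so the notation is set up afresh.

\subsection*{A compact family of generic curves}
Let $\alpha:X\to T$ be the given morphism and suppose that $X$ contains a Brody curve $f$, say with $|df|\le1$. By Liouville's theorem, $(\alpha\circ f)'$ is a constant vector $\xi$. The fibers of $\alpha$ contain no entire curve, by \cite{GHX2}, so $\xi\ne0$. The curves $g$ with $|dg|\le1$ and $(\alpha\circ g)'=\xi$ form a compact, translation invariant family of nonconstant maps.

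For such a $g$, with Zariski closure $Z$, let $K_j$ be the function field of the Zariski closure of its parametrized $j$-jets, and let $K_{-1}$ be that of $\alpha(Z)$. The derivation $\partial:=d/dz$ preserves $K_{-1}$. Differentiating algebraic relations shows that the numbers $\operatorname{trdeg}(K_j/K_{j-1})\le2$ are nonincreasing in $j\ge0$. So we can choose $g$ for which the sequence $(\operatorname{trdeg}K_j)_{j\ge0}$ is lexicographically least. All members of the closure $\mathcal B$ of the set of its translates then have the same jet closures.

From now on, we take these fields over a countable algebraically closed field of definition $\Bbbk$. We put $K:=\bigcup K_j$ and $\Omega_j:=\Omega_{K_j/\Bbbk}\otimes K$.

Fix a translation invariant probability measure on $\mathcal B$. For a set of nontrivial valuations of $K$, let $\lambda$ give the expected number of $z\in[0,1)^2$ with $v_z$ in this set. The rings $\mathcal O_v$ that occur are $\partial$-stable. By compactness, each $|v(a)|$ is $\lambda$-integrable.

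\begin{lemma}
Let $b\in K$ and let $\varphi$ be a Borel function of $v$, with $|\varphi|$ bounded by a finite sum of functions $|v(a)|$. If, almost surely, $\Res_zb(g)\ge\varphi(v_z)$ for all $z$, then $\int\varphi\,d\lambda\le0$.
\end{lemma}

\proof
Write $b$ as a quotient of two Green-Griffiths jet differentials. By compactness of $\mathcal B$, the denominator has at most $n_0$ zeros in any disc of radius $2$, and $|b(g)|\le C$ at distance $\ge1/(10n_0)$ from its zeros. We can thus move the boundary of a square of side $R$, by a distance $\le1$, to a contour of length $O(R)$ on which $|b(g)|\le C$. So the sum of $\varphi(v_z)$ over the square is $\le O(R)$. Its expectation is $R^2\int\varphi\,d\lambda$.
\endproof

Taking $b=\pm\partial a/a$ gives the product formula $\int v(a)\,d\lambda=0$. So line bundles on models of the $K_j$ have degrees. These are nonnegative for effective divisors, and positive for the hyperplane class, by Picard's theorem. Fix a model $Z'$ of $Z$. For a subspace $E\subset\Omega_0$, put $\deg E:=\int v_{Z'}(\omega)\,d\lambda$, where $\omega$ generates $\det E$. These degrees are bounded above, and $\deg\Omega_0>0$ since $Z$ is of general type.

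\subsection*{The symbol}
Let $r\le2$ be the eventual value of $\operatorname{trdeg}(K_j/K_{j-1})$, and fix an index $l\ge0$ at which it is attained, with $l=0$ if $r=2$. For a transcendence basis $y_1,\dots,y_r$ of $K_l/K_{l-1}$, all the $\partial^jy_i$ with $j\ge1$ are algebraically independent over $K_l$, and:
\begin{equation}\label{dec}
\partial a=\partial_0a+\sum_{i=1}^r\partial_ia\cdot\partial y_i\qquad(a\in K_l),
\end{equation}
where the $\partial_i$ are derivations of $K_l$. Those with $i\ge1$ vanish on $K_{l-1}$. They define the {\sl symbol} $\varsigma:\Omega_l\to K^r$, whose kernel is $\Omega_{l-1}$. For models $Y$ of $K_l$ dominating $Z'$, set:
\[
s_Y(v):=v_Y(\partial_1\wedge\dots\wedge\partial_r),\qquad s(v):=\inf_Ys_Y(v).
\]

We shall use Demailly's theorem \cite[Corollary~2.38]{Dem11}. {\em Let $V$ be a possibly singular distribution on a projective manifold, let $K_V$ be the sheaf of locally bounded sections of $\det V^*$, and let $F$ be a $\mathbb Q$-line bundle such that $K_V\otimes F$ is big. Then $V$ carries a nonzero, locally bounded Green-Griffiths jet differential with values in a positive multiple of $F$.}

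\begin{lemma}
One has $\int s_Y\,d\lambda\ge0$ for all $Y$. Hence $s$ is finite almost everywhere and $\int s\,d\lambda\ge0$.
\end{lemma}

\proof
Let $\eta$ be a holomorphic $1$-form on $T$ with $\eta(\xi)=1$, and let $w:=\partial_0\wedge\dots\wedge\partial_r$. Then $i_\eta w=\partial_1\wedge\dots\wedge\partial_r$. So $w$ defines a distribution $V$ of rank $r+1$, and $v_Y(w)\le s_Y(v)$.

On some model $Y'\to Y$, the coefficients of $w$ on $Y$ generate $\mathcal O(-\Theta)$, for a divisor $\Theta$. This line bundle is contained in $K_V$. Apply Demailly's theorem to $F=\Theta+\varepsilon L$, with $L$ ample on $Y'$. The reparametrized jets of a curve $g\in\mathcal B$ are Zariski dense among the jets tangent to $V$. So after composition with a suitable jet of reparametrization, the differential obtained does not vanish on $g$. By the product formula, $\deg F\ge0$. Thus $\int v_Y(w)\,d\lambda=\deg\Theta\ge0$. As $s_Y$ decreases on higher models, monotone convergence concludes.
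\endproof

Let $\mathcal O_{v,l}:=\mathcal O_v\cap K_l$, and let $\Lambda_v\subset\Omega_l$ be the $\mathcal O_v$-module generated by $d\mathcal O_{v,l}$.

\begin{lemma}
For almost every $v$, the module $\Lambda_v$ is free of finite rank, and $\nabla:=L_\partial$ maps $\Lambda_v\cap\Omega_{l-1}$ into $\Lambda_v$.
\end{lemma}

\proof
Since $s(v)$ is finite, we can choose $y_1,\dots,y_r\in\mathcal O_{v,l}$ for which the determinant of the $\varsigma(dy_i)$ has least valuation. Rewrite \eqref{dec} in this basis. By Cramer's rule, $\partial_1,\dots,\partial_r$ preserve $\mathcal O_{v,l}$, hence so does $\partial_0$. Differentiating \eqref{dec} gives the second assertion.

For the first one, it suffices to see that $v|_{K_l}$ is trivial or divisorial. If it has a uniformizer $\pi$, then some $\partial_i\pi$ is a unit, because $v(\partial\pi)<v(\pi)$. Taylor expansion along this $\partial_i$ shows that $v|_{K_l}$ is an integer multiple of the valuation of a formal leaf of $\partial_i$. There are countably many derivations of $K_l$. So by Lemma~1, almost every nontrivial $v|_{K_l}$ is an atom of the image of $\lambda$. The elements $p$ of Lemma~1 satisfy $\int\max(0,v(p))\,d\lambda\le Cm$, by the product formula. Hence these atoms are divisorial.
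\endproof

\subsection*{End of the proof}
Let $\omega$ generate the determinant of a $\nabla$-stable subspace of $\Omega_{l-1}$, and write $\nabla\omega=b\,\omega$. By Lemma~10, $\Res_zb(g)$ is almost surely the order of $\omega$ with respect to the lattice $\Lambda_{v_z}$. To contradict Lemma~8, we find such an $\omega$ whose order is at least some $\varphi(v)$ with $\int\varphi\,d\lambda>0$.

If $r=2$, we take the stable subspace $\Omega_{-1}$ and $\varphi(v)=v_{Z'}(\omega)$. Indeed, Lemma~9 gives:
\[
\deg\Omega_{-1}=\deg\Omega_0+\int s_{Z'}\,d\lambda>0.
\]

If $r\le1$, fix a small $\varepsilon>0$ and choose $E\subset\Omega_0$ for which $\deg E-\varepsilon\dim E$ is positive and within $\varepsilon/2$ of its supremum. Then $\deg E>\deg F$ for all proper subspaces $F\subset E$. Let $E_v\subset\Lambda_v$ be the lattice induced on $E$ by $\Omega_{Z'}$, and let $E_j:=E+\dots+\nabla^jE$.

We show by induction that $\nabla^jE_v\subset\Lambda_v\cap\Omega_{l-1}$. Assume this for the indices below $j$. Then $\nabla^jE_v\subset\Lambda_v$ by Lemma~10, and $\varsigma\circ\nabla^j$ is $K$-linear on $E$. If this map were nonzero, then $r=1$ and its values on $E_v$ would have valuation $\ge s(v)$. Its kernel $F$ would satisfy:
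\[
\deg E-\deg F\le-\int s\,d\lambda\le0,
\]
contrary to the choice of $E$.

So $\bigcup E_j$ is a stable subspace of $\Omega_{l-1}$. Let $F_j$ be the kernel of $\nabla^j:E\to E_j/E_{j-1}$. Let $\omega_E$ and $\omega_{F_j}$ generate $\det E$ and $\det F_j$, and let $\omega$ be the corresponding generator of $\det\bigcup E_j\simeq\bigotimes_j\det(E/F_j)$. Its order in $\Lambda_v$ is at least:
\[
\varphi(v):=\sum_{F_j\ne E}\big(v_{Z'}(\omega_E)-v_{Z'}(\omega_{F_j})\big),
\]
which has positive integral. Thus $X$ contains no Brody curve, and it is hyperbolic by \cite{Brody}.\qed

\section*{\S7.~Appendix: formal leaves}\label{S7}

\subsection*{Proof of Lemma~1}
We use only that $K$ is finitely generated over $\Bbbk$, say of transcendence degree $q$. The reduction below is a classical one, due to Hurwitz.

Given a formal leaf with valuation $v$, choose $a\in K^*$ with $w:=v(a)>0$, and generators $y_1,\dots,y_h\in\mathcal O_v$ of $K$. Enlarge $\kappa$ and change $t$ so that $a=t^w$. Then $\theta:=t\,d/dt=(wa/\partial a)\,\partial$ preserves $K$. Each generator $y$ thus satisfies an equation $F(y,\theta y,\dots,\theta^uy)=0$ over $\Bbbk$ whose partial derivatives do not all vanish at $y$. Let $n_1$ be the least order in $t$ of these derivatives.

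For a large $n_0>n_1$, write $y=\bar y+t^{n_0}\psi$, where $\bar y$ is a polynomial of degree $\le n_0$ and $\psi=\sum_{n\ge1}\psi_nt^n$. Expand $F$ at $\bar y$ and divide by $t^{n_0+n_1}$. This gives:
\begin{equation}\label{hur}
L(\theta)\,\psi=t\,\Phi(t,\psi,\dots,\theta^u\psi),\qquad L(n)\ne0\ \text{ for }n\ge1,
\end{equation}
where $L$ and $\Phi$ are polynomials determined by $F$ and $\bar y$. So the $\psi_n$ are rational functions of the coefficients of $\bar y$. Consequently $v$ is determined by the generators, the equations $F$, the integers $n_0$, and the ideal of relations over $\Bbbk$ between the coefficients of the $\bar y$. These data form a countable set.

Replace $\kappa$ by the finitely generated field that the coefficients of the $y_i$ generate. This field is algebraic over the residue field of $v$. Indeed, if $c_n$ is the coefficient of $t^n$ in $y$, then $(n!\,c_n)^w$ is the residue class of $a^{-n}\big(\theta(\theta-1)\cdots(\theta-n+1)y\big)^w$.

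If $v$ is not divisorial, we thus have $\kappa=\Bbbk(B)$, with $B$ normal, projective and of dimension $\le q-2$. Let $H$ be an effective ample divisor on $B$ bounding the poles of the coefficients of all the $\bar y$, $L$ and $\Phi$. The divisor $H_j:=H+\operatorname{div}L(j)$ is effective. By \eqref{hur}, $L(n)\psi_n$ is a combination of products of coefficients of $\psi$ whose indices have sum $\le n-1$. By induction, the polar divisor of $\psi_n$ is at most:
\[
(2n-1)H+\sum_{j\le n}\lfloor n/j\rfloor\,H_j.
\]

Consider now the polynomials of degree $\le m$ in the $y_i$. Their coefficients of order $<Mm$ have poles bounded by a single divisor, which is linearly equivalent to $O(m\log m)\,H$ for fixed $M$. Vanishing to order $Mm$ therefore imposes $O\big(m\,(m\log m)^{q-2}\big)=o(m^q)$ linear conditions over $\Bbbk$. But these polynomials span a subspace of $K$ of dimension $\ge cm^q$, so a nonzero $p$ exists for large $m$.\qed

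\begin{thebibliography}{99}\footnotesize
\bibitem{BK} G.~B\'erczi, F.~Kirwan, {\em Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. {\bf 235} (2024).
\bibitem{Bost} J.-B.~Bost, {\em Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES {\bf 93} (2001).
\bibitem{Brody} R.~Brody, {\em Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. {\bf 235} (1978).
\bibitem{Brotbek} D.~Brotbek, {\em On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES {\bf 126} (2017).
\bibitem{Brunella} M.~Brunella, {\em Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. {\bf 45} (1999).
\bibitem{Dem97} J.-P.~Demailly, {\em Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. {\bf 62}, Part~2 (1997).
\bibitem{Dem11} J.-P.~Demailly, {\em Holomorphic Morse inequalities and the Green-Griffiths-Lang conjecture}, Pure Appl. Math. Q. {\bf 7} (2011).
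\bibitem{DMR} S.~Diverio, J.~Merker, E.~Rousseau, {\em Effective algebraic degeneracy}, Invent. Math. {\bf 180} (2010).
\bibitem{Ein} L.~Ein, {\em Subvarieties of generic complete intersections}, Invent. Math. {\bf 94} (1988).
\bibitem{GHX1} B.~Guo, L.~Hou, S.-Y.~Xie, {\em Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
\bibitem{GHX2} B.~Guo, L.~Hou, S.-Y.~Xie, {\em Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem{JW} P.~Jones, T.~Wolff, {\em Hausdorff dimension of harmonic measures in the plane}, Acta Math. {\bf 161} (1988).
\bibitem{Lang} S.~Lang, {\em Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. {\bf 14} (1986).
\bibitem{McQ} M.~McQuillan, {\em Diophantine approximations and foliations}, Publ. Math. IH\'ES {\bf 87} (1998).
\bibitem{Merker} J.~Merker, {\em Low pole order frames on vertical jets of the universal hypersurface}, Ann. Inst. Fourier {\bf 59} (2009).
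\bibitem{NWY} J.~Noguchi, J.~Winkelmann, K.~Yamanoi, {\em Degeneracy of holomorphic curves into algebraic varieties}, J. Math. Pures Appl. {\bf 88} (2007).
\bibitem{Siu} Y.-T.~Siu, {\em Hyperbolicity in complex geometry}, The legacy of Niels Henrik Abel, Springer, 2004; {\em Hyperbolicity of generic high-degree hypersurfaces in complex projective space}, Invent. Math. {\bf 202} (2015).
\bibitem{Voisin} C.~Voisin, {\em On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. {\bf 44} (1996); correction, {\bf 49} (1998).
\bibitem{Whitney} H.~Whitney, {\em Tangents to an analytic variety}, Ann. of Math. {\bf 81} (1965).
\bibitem{Xu} G.~Xu, {\em Subvarieties of general hypersurfaces in projective space}, J. Differential Geom. {\bf 39} (1994).
\bibitem{Yam} K.~Yamanoi, {\em On fundamental groups of algebraic varieties and value distribution theory}, Ann. Inst. Fourier {\bf 60} (2010).
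\end{thebibliography}

\end{document}
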